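\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{result}[definition]{Result}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\OM}{\Omega}
\newcommand{\smoo}{\mathcal{C}}
\newcommand{\bdy}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\lap}{\lessapprox}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Lev}{\mathcal{L}}

\begin{document}

\title[Boundary singularities of biholomorphisms]{Propagation of boundary singularities\\ of biholomorphisms in complex manifolds}
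\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a biholomorphism between smoothly bounded pseudoconvex domains in arbitrary complex
manifolds, and suppose that $F$ extends to a homeomorphism of the closures. We prove that the local
H\"older exponent of $F$ obeys a minimum principle. Hence the set where $F$ fails to be a smooth
diffeomorphism is a local maximum set. We assume neither compactness, nor finite type, nor any
regularity of the Bergman projection. Pseudoconvexity can also be dropped if $F$ and $F^{-1}$ are
H\"older continuous of some order greater than $1/2$. In either case, $F$ extends to a diffeomorphism
of the closures whenever the source is relatively compact in a Stein manifold.
\end{abstract}

\keywords{Biholomorphic maps, boundary regularity, complex manifolds, local maximum sets, visibility}
\subjclass[2020]{Primary: 32H40; Secondary: 32F45, 32T27, 32V10}

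\maketitle

\section{Introduction and statement of results}\label{S:intro}

Much of the interest in visibility relative to the Kobayashi distance comes from its use in extending
holomorphic maps continuously to the boundary. This was developed for domains in $\C^n$ by
Bharali--Zimmer \cite{BZ1, BZ2}, and Masanta \cite{Ma} carried the notion over to domains in arbitrary
complex manifolds. Behind this application lies an older question: \emph{does a biholomorphism between
smoothly bounded domains extend to a diffeomorphism of their closures?}

Fefferman \cite{Fe} proved that it does for strongly pseudoconvex domains. By work of Bell--Ligocka
\cite{BL} and Bell \cite{Be}, it does for bounded pseudoconvex domains in $\C^n$ one of which has a
globally regular Bergman projection. This covers domains of finite type \cite{Ca} and domains with a
plurisubharmonic defining function \cite{BS1}. However, global regularity fails on worm domains
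\cite{Ch}, and in general complex manifolds the answer to the question is negative \cite{Ba}.

Metric methods such as visibility stop at continuity. In this paper we study the passage from
continuity to smoothness. We show that the only possible obstruction is a local maximum set in the
boundary, along which the singularities must propagate.

\subsection{A minimum principle for boundary regularity}
Throughout, $X_1$ and $X_2$ are complex manifolds of dimension $n\geq 2$, and $\OM_j\subset X_j$ are
domains with $\smoo^\infty$-smooth boundaries. They need \textbf{not} be relatively compact. We are given
a homeomorphism $F:\overline\OM_1\to\overline\OM_2$ that maps $\OM_1$ biholomorphically onto $\OM_2$,
and we write $G:=F^{-1}$. The symbol $\smoo^\gamma$ denotes the usual H\"older class up to the boundary,
with $\smoo^0$ the continuous maps.

\begin{definition}
For $x\in\bdy\OM_1$, let
\[
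 \gamma_F(x):=\sup\{\gamma\geq 0: F\in\smoo^\gamma \text{ near } x \text{ and } G\in\smoo^\gamma \text{ near } F(x)\}\in[0,\infty].
\]
The \emph{singular set} $\Sigma_F$ is the closure of $\{\gamma_F<\infty\}$. We call $x$ \emph{tame} if
$\OM_1$ is pseudoconvex near $x$, or if $\gamma_F(x)>1/2$.
\end{definition}

The function $\gamma_F$ is lower semicontinuous. The set $\Sigma_F$ consists exactly of the points near
which $F$ is not a $\smoo^\infty$-diffeomorphism. Our main result says that $\gamma_F$ behaves like a
plurisuperharmonic function.

\begin{theorem}\label{T:min}
Let $x\in\bdy\OM_1$ be a tame point with $\gamma_F(x)<\infty$, and let $\psi$ be a smooth strictly
plurisubharmonic function defined near $x$. Then $(\gamma_F-\psi)|_{\bdy\OM_1}$ does not have a local
minimum at $x$.
\end{theorem}

A closed set $\Sigma$ is a \emph{local maximum set} if no smooth strictly plurisubharmonic function,
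defined near a point of $\Sigma$, has a local maximum on $\Sigma$ at that point (cf.~\cite{Sl}).
Complex curves are examples.

\begin{theorem}\label{T:sing}
If every point of $\bdy\OM_1$ is tame, then $\Sigma_F$ is either empty or a local maximum set.
\end{theorem}

\begin{remark}
The second alternative does occur. On $\C\times\{\im w>0\}$, the automorphism
$F(z,w)=(z+w^a,w)$, with $a>0$ not an integer, has $\Sigma_F=\C\times\{0\}$. The proofs of both theorems
are local. They therefore apply equally to maps between one-sided neighbourhoods of pieces of
hypersurfaces.
\end{remark}

\subsection{Sufficient conditions for smooth extension}
A compact local maximum set has no neighbourhood carrying a strictly plurisubharmonic function. This gives the following theorem.

\begin{theorem}\label{T:global}
Suppose $\bdy\OM_1$ is compact and has a neighbourhood that carries a smooth strictly plurisubharmonic
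function (for instance, $\OM_1$ is relatively compact in a Stein manifold). Assume either that
\begin{itemize}
 \item[$(a)$] $\OM_1$ is pseudoconvex, or that
 \item[$(b)$] $F$ and $G$ are of class $\smoo^\gamma$ for some $\gamma>1/2$.
\end{itemize}
Then $F$ is a $\smoo^\infty$-diffeomorphism of $\overline\OM_1$ onto $\overline\OM_2$.
\end{theorem}

In $(b)$, nothing is assumed about the Levi form. In arbitrary manifolds, we obtain a counterpart for
smoothness of the principle in \cite{Ma} that totally disconnected sets do not obstruct visibility.

\begin{corollary}\label{C:removable}
Suppose every point of $\bdy\OM_1$ is tame. If $\Sigma_F$ is totally disconnected, or has zero
$2$-dimensional Hausdorff measure, then it is empty.
\end{corollary}

Any theorem on homeomorphic extension can now be upgraded. Here is an instance for the basic class of
visibility domains, the Goldilocks domains of \cite{BZ1}.

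\begin{corollary}\label{C:gold}
Every biholomorphism between smoothly bounded pseudoconvex Goldilocks domains in $\C^n$ extends to a
$\smoo^\infty$-diffeomorphism of their closures.
\end{corollary}

Our results stop short of the general question in two respects. We assume that $F$ extends to a
homeomorphism. Also, without pseudoconvexity, we do not know whether the threshold $1/2$ can be lowered.

\subsection{Earlier work and the idea of the proof}
The closest earlier results are the local regularity theorems of Nirenberg--Webster--Yang \cite{NWY} and
Pinchuk--Khasanov \cite{PK} for strongly pseudoconvex hypersurfaces, and of Bell--Catlin \cite{BC} for
pseudoconvex hypersurfaces of finite type. A preprint of Krantz \cite{Kr} states a smooth extension theorem
for bounded pseudoconvex domains under a Lipschitz-type hypothesis on the map. We use none of these
results. Theorem~\ref{T:sing} is in the spirit of the propagation theorem of Hanges--Treves \cite{HT}, but
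it presupposes no complex curve in the boundary.

The proof has two halves. First, the normal component of $(F')^{-1}$ has a prescribed argument on the
boundary, so it can be reflected whatever the Levi form may be. This device goes back to Lempert
\cite{Le}; we justify it for rough maps by a version of Julia's lemma. The tangential derivative of the
normal component is the Levi form applied to the remaining components. The errors are small enough that we can
divide by the Levi form as soon as it is a large multiple of the distance to the boundary. At low
regularity, this uses a quantitative form of the observation of Boas--Straube \cite{BS2} that
D'Angelo's $1$-form is closed on the Levi null space. Second, the maximum principle shows that the
derivatives of $F$ are worst precisely at points where the Levi form is that large.

\section{Analytic preliminaries}\label{S:prelim}

\subsection{Conventions}
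Until the end of Section~\ref{S:ineq}, we fix a tame point $x$. We work in charts, on small
neighbourhoods of $x$ and $F(x)$ that we shrink when needed. If $\OM_1\cap B$ is pseudoconvex for a small ball
$B$ around $x$, then so is its image under $F$. Thus we are in at least one of these cases:
\begin{itemize}
 \item[(P)] $\OM_1$ and $\OM_2$ are pseudoconvex near $x$ and $F(x)$;
 \item[(H)] $F,G\in\smoo^\gamma$ near $x$ and $F(x)$, for some $\gamma>1/2$.
\end{itemize}
Both are symmetric in $F$ and $G$, so each statement below has a counterpart with the two maps
interchanged.

Choose affine coordinates $(z,w)$ and $(Z,W)$ in $\C^{n-1}\times\C$ in which, locally,
$\OM_1=\{r>0\}$ and $\OM_2=\{\sigma>0\}$, where
\[
 r=\im w-\varphi_1(z,\re w),\qquad \sigma=\im W-\varphi_2(Z,\re W).
\]
Let $e$ and $\nu$ be the constant vectors $\bdy/\bdy w$ and $\bdy/\bdy W$. Up to scalars, they can be any
vectors outside the complex tangent spaces at $x$ and $F(x)$. A \emph{slice} is the intersection of $\OM_1$
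with a line $z=\text{const}$. Put
\[
 P:=(F')^{-1}=G'\circ F,\qquad V:=P\nu,\qquad F_w:=F'e .
\]
These are holomorphic on $\OM_1$. At a point $p\in\OM_1$ we write $\delta=r(p)$. The notation $A\lap B$
means that, for every $\eps>0$, $|A|\leq C_\eps\delta^{-\eps}B$.

For $v\in\C^n$ let $v^T:=v-(\bdy r(v)/r_w)e$, which lies in $\ker\bdy r$. Let
$\Lev(v):=-\bdy\dbar r(v^T,\overline{v^T})$. This Hermitian form does not depend on $\im w$, and
\begin{equation}\label{E:hess}
 \bdy\dbar r(v,\bar v)=-\Lev(v)+O(|v|\,|\bdy r(v)|).
\end{equation}
In case (P), $\Lev\geq0$ on a full neighbourhood of $x$, and $\ell_1:=\Lev^{1/2}$ is a seminorm. We define
$\ell_2$ from $\sigma$ in the same way.

The following facts are classical.

\begin{result}\label{R:std}
\begin{itemize}
 \item[$(a)$] \emph{(Hardy--Littlewood.)} Let $\gamma>0$ be a non-integer and $m>\gamma$ an integer. A
 holomorphic function $h$ is $\smoo^\gamma$ near a boundary point if and only if
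 $|\nabla^mh|\lesssim\delta^{\gamma-m}$ near that point.
 \item[$(b)$] \emph{(Interpolation.)} Given $j$ and $\eta>0$, there are $m$ and $C$ such that
 $|\nabla^ju(0)|\leq C\|u\|_\infty^{1-\eta}\|u\|_{\smoo^m}^{\eta}$ for smooth $u$ on $\frac12\overline\D$.
 \item[$(c)$] Let $u$ be continuous on a closed upper half-disc, smooth inside, and zero on the diameter. Let
 $y$ denote the height. If $|\Delta u|\lesssim y^{a-2}$ with $0<a<2$ and $a\neq1$, then $u\in\smoo^a$ on
 smaller half-discs, and $|\nabla u|\lesssim y^{a-1}$ there if $a<1$. If $a>2$ is not an integer and
 $\Delta u\in\smoo^{a-2}$, then $u\in\smoo^a$ on smaller half-discs. All bounds are uniform.
\end{itemize}
\end{result}

We use $(b)$ as follows. If $u\lap\delta^a$ and $\|u\|_{\smoo^m}\leq C_m\delta^{-N}$ for all $m$, with $N$
independent of $m$, then $\nabla^ju(0)\lap\delta^a$ for every $j$.

\subsection{Distance to the boundary and analytic discs}

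\begin{lemma}\label{L:hopf}
We have $\sigma\circ F\lap\delta$ and $\delta\lap\sigma\circ F$. In case {\rm(H)}, $\bdy\sigma(F_w)$ and
$\bdy r(V)$ are bounded.
\end{lemma}

\begin{proof}
Let $u=\sigma\circ F$, restricted to a slice. In case (H) we may take $\gamma<1$. Then
$|\Delta u|\lesssim|F_w|^2\lesssim\delta^{2\gamma-2}$. By Result~\ref{R:std}$(c)$, $\nabla u$ is bounded. So
$\bdy\sigma(F_w)$ is bounded and $u\lesssim\delta$. The other assertions follow by symmetry.

In case (P), \eqref{E:hess} gives $\Delta u\leq C|F_w||\nabla u|$. Take a disc $\{|w-w_*|<R\}$ of fixed small
radius in the slice, and put $y=R-|w-w_*|$ and $h=y^{1+\eps}$. Since $F$ is uniformly continuous,
$|F_w|=o(1/y)$ as $y\to0$. Hence, on a thin annulus $\{0<y<R_1\}$,
\[
 \Delta h=(1+\eps)y^{\eps-1}\big(\eps-y/|w-w_*|\big)>C|F_w||\nabla h| .
\]
So $u/h$ has no interior minimum in this annulus. Apply this to slightly smaller concentric discs, for
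which $u/h\to\infty$ at the rim. We get $u\geq c_\eps y^{1+\eps}$, with $c_\eps>0$ determined by the values
of $u$ on $\{y=R_1\}$. Discs tangent to the boundary now give $\delta\lap\sigma\circ F$. The reverse
estimate follows by symmetry.
\end{proof}

It follows that, near any boundary point close to $x$ at which $F,G\in\smoo^\gamma$,
\begin{equation}\label{E:P}
 \nabla^jP\lap\delta^{\min(0,\gamma-1-j)},\qquad j\geq0 .
\end{equation}
For $\gamma\leq1$, use the bound for $G'$, Lemma~\ref{L:hopf} and Cauchy's estimates. For $\gamma>1$, note
that $P$ is bounded and is the inverse of $F'\in\smoo^{\gamma-1}$.

Call a holomorphic map $g:\D\to\OM_1$ a \emph{level disc at $p$} if $g(0)=p$,
$\delta/2\leq r\circ g\leq2\delta$, and $|g-p|\lesssim\delta^{1/4}$. For a small constant $c>0$, there are affine
level discs of radius $c\delta$ in every direction, and of radius $c\delta^{1/2}$ in every direction in
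$\ker\bdy r$. Pseudoconvexity gives larger ones.

\begin{lemma}\label{L:quartic}
In case {\rm(P)}, let $v\in\ker\bdy r(p)$ be nonzero, and put
$\|v\|:=\delta^{-1/4}|v|+\delta^{-1/2}\ell_1(v)$. There is a level disc $g$ at $p$ with $g'(0)=cv/\|v\|$.
\end{lemma}

\begin{proof}
Assume $|v|=1$ and let $\lambda=\Lev(v)$. Choose bounded constants $c_2,c_3$ so that
$u(s):=r(p+sv+(c_2s^2+c_3s^3)e)-\delta$ has no terms $s^2$, $s^3$. Then
\[
 u=-\lambda|s|^2+2\re(as^2\bar s)+O(|s|^4).
\]
By \eqref{E:hess}, $u_{s\bar s}\leq C|u_s|$. Hence $|a||s|\lesssim\lambda+|s|^2$ for all small $s$, and so
$|a|\lesssim\lambda^{1/2}$. Therefore $|u|\leq\delta/2$ for $|s|\leq c/\|v\|$.
\end{proof}

\begin{lemma}\label{L:image}
Let $g$ be a level disc at $p$ and $v=g'(0)$. Then $|F'v|\lesssim1$, and each derivative of
$\sigma\circ F\circ g$ at $0$ is $\lap\delta$. In particular $\bdy\sigma(F'v)\lap\delta$ and, in case {\rm(P)},
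$\ell_2(F'v)\lap\delta^{1/2}$.
\end{lemma}

\begin{proof}
The map $F\circ g$ is bounded and holomorphic, so all its derivatives are bounded on $\frac12\overline\D$.
By Lemma~\ref{L:hopf}, $\sigma\circ F\circ g\lap\delta$. Now apply Result~\ref{R:std}$(b)$ and \eqref{E:hess}.
\end{proof}

Applying this to $F$ and to $G$, with discs of radius comparable to the depth, we get
\begin{equation}\label{E:apriori}
 |\bdy\sigma(F_w)|+|\bdy r(V)|\lap1,\qquad\text{and, in case (P),}\quad
 \ell_2(F_w)+\ell_1(V)\lap\delta^{-1/2}.
\end{equation}

\subsection{The argument of the normal}
Since $\im\sigma_W=-1/2$, the function $\theta:=\arg\sigma_W$ is smooth near $F(x)$.

\begin{lemma}\label{L:theta}
In case {\rm(P)}, for all $u,v\in\C^n$,
\[
 |\bdy\dbar\theta(u,\bar v)|\lesssim\big(\ell_2(u)+|\bdy\sigma(u)|\big)|v|+|u|\big(\ell_2(v)+|\bdy\sigma(v)|\big).
\]
\end{lemma}

\begin{proof}
We may assume that $u,v\in H:=\ker\bdy\sigma$. Extend them as constant combinations of a smooth frame of $H$.
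Put $N=\nu/\sigma_W$, $T=i(N-\bar N)$, $\omega=i\bdy\dbar\sigma$ and $\alpha=\iota_T\omega$. Then
$\alpha=-\dbar\log\sigma_W-\bdy\log\overline{\sigma_W}$, so $d\alpha=-2i\bdy\dbar\theta$. As $\omega$ is
closed, $d\alpha$ is the Lie derivative of $\omega$ along $T$. Thus
\[
 -2i\bdy\dbar\theta(u,\bar v)=T\big(\omega(u,\bar v)\big)-\omega([T,u],\bar v)-\omega(u,[T,\bar v]).
\]
The field $T$ is tangent to the level sets of $\sigma$. Also $i\bdy\sigma(T)=-1$ and $d(i\bdy\sigma)=-\omega$.
Hence, for each section $Y$ of $H\oplus\bar H$, the field $[T,Y]+\alpha(Y)T$ is again such a section. The
$T$-components of the two brackets therefore contribute
$\alpha(u)\alpha(\bar v)-\alpha(\bar v)\alpha(u)=0$. By the Cauchy--Schwarz inequality, their other
components contribute $O(|u|\ell_2(v)+\ell_2(u)|v|)$.

Finally, a non-negative function $f$ with bounded $\smoo^2$-norm satisfies $|Tf|\lesssim f^{1/2}$ on smaller sets. Apply
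this to $f=\ell_2(u+cv)^2$, with $|u|=|v|=|c|=1$, and polarize. This bounds $T(\omega(u,\bar v))$ in the
same way.
\end{proof}

\section{The normal component of the derivative}\label{S:normal}

By Borel's lemma, there is a smooth row vector $\vartheta$ near $x$ that equals $\bdy r$ on $\bdy\OM_1$ and
such that $\bdy_{\bar w}\vartheta$ vanishes to infinite order on $\bdy\OM_1$. Define
\[
 b:=\vartheta\cdot V,\qquad \wt V:=\exp(-2i\,\theta\circ F)\,V,\qquad \wt b:=\vartheta\cdot\wt V .
\]
Then $b=\bdy r(V)+O(\delta|V|)\lap1$. Moreover, $\bdy_{\bar w}b$ and all its derivatives are $O(\delta^m)$
for every $m$. If $F$ were a diffeomorphism up to the boundary, we would have $\arg b=\theta\circ F$ there.
The next lemma is a substitute for this fact.

\begin{lemma}\label{L:julia}
Let $x'\in\bdy\OM_1$ be close to $x$, and suppose $G$ is H\"older continuous near $F(x')$. There is
$\kappa>0$ such that, for each $\phi\in(-\pi/2,\pi/2)$,
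\[
 \re\big(\exp(i\phi-i\theta(F(p)))\,b(p)\big)\geq-\delta^{\kappa/2}
\]
for all $p$ near $x'$ with $\delta$ small enough (depending on $\phi$).
\end{lemma}

\begin{proof}
Let $G\in\smoo^\gamma$ with $0<\gamma\leq3/4$; in case (H) take $\gamma>1/2$. Fix $\kappa\in(0,\gamma/4)$,
with $2\kappa<2\gamma-1$ in case (H). Write $p=(z_0,w_0)$ and set
\[
 \lambda=\exp(i\phi-i\theta(F(p))),\qquad R=\delta^{1-\kappa},\qquad s=\delta^{1+\kappa}.
\]
Let $D$ be the part of the slice through $p$ where $|w-w_0|<R$. Since
$d\sigma(\lambda\nu)=2|\sigma_W|\cos\phi>0$ at $F(p)$, the function $\sigma$ increases in the direction
$\lambda\nu$ near $F(D)$ when $\delta$ is small. So
\[
 g(w):=G\big(F(z_0,w)+s\lambda\nu\big)
\]
maps $\overline D$ into $\OM_1$. It satisfies $|g-p|\leq\varrho:=C\delta^\gamma$. Let $u=r\circ g>0$.

\smallskip
\noindent\textbf{Claim.} \emph{There is a superharmonic function $h$ on $D$ with
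$|h-u|\lesssim\delta^{1+2\kappa}$.}

\smallskip
In case (H), compose $g$ with the first Taylor polynomial of $r$ at $p$. The result is harmonic, and the
error is $O(\varrho^2)$. In case (P), take $h=u^{1-\eta}\exp(-|g-p|^2/\varrho)$ with $\eta=C_1\varrho$. Put
$\xi=|\nabla\log u|$. By \eqref{E:hess}, $\Delta\log u\leq-\xi^2+C\xi|g'|$, and so
\[
 \Delta h/h\leq-\eta(1-\eta)\xi^2+(C+4)\xi|g'|-(4/\varrho-4)|g'|^2 .
\]
This is non-positive if $C_1$ is large and $\delta$ is small. By Lemma~\ref{L:hopf}, $u\lap R$. Hence
$h-u\lap\varrho R$, which proves the claim. \hfill$\blacktriangleleft$

\smallskip
Let $y=r(z_0,\cdot)$. On $D$ it differs from a harmonic function by $O(R^2)=O(\delta^{1+2\kappa})$. On
$\bdy D\cap\bdy\OM_1$ we have $u-y\geq0$. On the remaining arc of $\bdy D$ we have
$u-y\geq-C_\eps s\delta^{-\eps}$. Indeed, this is trivial where $y\leq s$. Where $y>s$, integrate the bound
\eqref{E:apriori} for $\bdy r(V)$ along the segment of length $s$ in the direction $\lambda\nu$. The arc has
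harmonic measure $O(\delta/R)$ at $w_0$. The minimum principle therefore gives
\[
 u(w_0)-\delta\geq-C_\eps\delta^{1+2\kappa-\eps}.
\]
On the other hand, Taylor's formula and Lemma~\ref{L:image} for $G$ give
\[
 u(w_0)-\delta-2s\re\big(\lambda\,\bdy r(V)\big)\lap s^2/\delta=\delta^{1+2\kappa}.
\]
Divide by $s$, and use $b-\bdy r(V)\lap\delta^\gamma$.
\end{proof}

We write $u\in\Lambda(a)$ if $\bdy_w^ju\lap\delta^{\min(0,a-j)}$ for all $j\geq0$. We also put
$\gamma':=\min(\gamma,1)$.

\begin{proposition}\label{P:normal}
Suppose $F,G\in\smoo^\gamma$ near $x$ and $F(x)$.
\begin{itemize}
 \item[$(a)$] Assume {\rm(P)} and $0\leq\gamma\leq1/2$. If $\gamma=0$, assume also that
 $\Lev(v)\geq\delta|v|^2$ for $v\in\ker\bdy r(p)$. Then $\bdy_w\wt b\lap\delta^{\gamma-1/2}$ on the level
 discs at $p$.
 \item[$(b)$] Assume that $\gamma>1/2$ is not an integer. Then $b\in\Lambda(\gamma)$,
 $\wt b\in\Lambda(\gamma+\gamma')$, and $|b|$ is bounded above and away from $0$ near $x$.
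\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: a factorization.} Near $x$, each slice is conformally a half-disc. The conformal maps are
smooth up to the boundary, uniformly in $z$. Let $\zeta$ be the resulting coordinate, so that
$y=\im\zeta$ is comparable to $r$. Let $f$ be the restriction of $F$ to the slice.

Cut off $\theta\circ f$ near the ends of the diameter and take its Poisson integral. This gives a
holomorphic function $\Theta$, normalized at an interior point, such that $q:=\theta\circ f-\im\Theta$
vanishes on the middle part of the diameter. Since $\im\Theta$ is uniformly continuous, $\Theta'=o(1/y)$.
Hence $\exp(\pm\Theta)\lap1$. Put $A:=b\exp(-\Theta)$. Then $A\lap1$, the function $\bdy_{\bar\zeta}A$ is flat
on the diameter, and
\begin{equation}\label{E:factor}
 \wt b=\exp(\overline\Theta)\exp(-2iq)A,\qquad
 \bdy_w^j\wt b=\exp(\overline\Theta)\,\bdy_w^j\big(\exp(-2iq)A\big).
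\end{equation}

\emph{Step 2: reflection.} Consider a point of the diameter at which Lemma~\ref{L:julia} applies. Using
$\phi$ close to $\pm\pi/2$, we see that near this point $|A+1|\geq1/2$ and $\arg(A+1)\to0$ as $y\to0$. The
function $\bdy_{\bar\zeta}\log(A+1)$ is flat on the diameter. By boundary regularity for the Dirichlet
problem, $\log(A+1)$ is smooth up to the diameter there. So $A$ is smooth, and real on the diameter, near
this point.

Extend $A$ by $A(\bar\zeta)=\overline{A(\zeta)}$. Across such points it satisfies
$\bdy_{\bar\zeta}A=E$, where $E$ is smooth with uniform bounds. If this equation holds on a disc of radius $R$
centred on the diameter, then interior estimates give
\begin{equation}\label{E:A}
 |\nabla^jA|\leq C_{j,\eps}R^{-j-\eps}\quad\text{on the concentric disc of radius } R/2 .
\end{equation}
When $\gamma>0$, Lemma~\ref{L:julia} applies everywhere near $x$. So \eqref{E:A} holds with $R$ fixed.

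\emph{Step 3: reflection when $\gamma=0$.} Near a strongly pseudoconvex point $x'$, Lemma~\ref{L:image}
for $G$ gives $\ell_1(Pu)\lap\delta^{-1/2}$ and $\bdy r(Pu)\lap1$ for unit vectors $u$. Hence
$P\lap\delta^{-1/2}$ there, and $G$ is H\"older continuous near $F(x')$. Thus Step~2 applies wherever the
determinant $J(z,\re w)$ of the Levi matrix is nonzero.

By hypothesis, $J(p)\gtrsim\delta^{n-1}$. Fix a small $\eps>0$. If $J$ vanished to infinite order at a point
within distance $\delta^{\eps}$ of $p$, Taylor's formula would give $J(p)\leq C_m\delta^{\eps m}$ for every $m$.
This is impossible for small $\delta$. So, within that distance of $p$, the zero set of $J$ lies in the
countable union of the smooth hypersurfaces $\{\bdy^\beta J=0,\ d\bdy^\beta J\neq0\}$. By Sard's theorem,
for almost every $z$ the boundary of the slice meets this zero set in a countable closed set.

Such a set is removable for the equation $\bdy_{\bar\zeta}A=E$. Indeed, $A\in L^3$, and compact countable
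sets admit cut-off functions whose gradients are arbitrarily small in $L^{3/2}$. Therefore \eqref{E:A} holds
with $R=\delta^{2\eps}$ on almost every slice passing within $O(\delta^{1/4})$ of $p$.

\emph{Step 4: conclusion.} We have $\Delta q=4\bdy\dbar\theta(f',\overline{f'})$. In $(a)$,
Lemma~\ref{L:theta} and \eqref{E:apriori} give $\Delta q\lap y^{\gamma-3/2}$. So
$\nabla q\lap y^{\gamma-1/2}$ by Result~\ref{R:std}$(c)$. Now \eqref{E:factor} and \eqref{E:A} give the
required bound on almost every slice, hence on all of them by continuity.

In $(b)$, $\Theta\in\smoo^\gamma$ by Privalov's theorem. So $b=A\exp\Theta$ is bounded and lies in
$\Lambda(\gamma)$. If $\gamma<1$ then $|\Delta q|\lesssim y^{2\gamma-2}$, and if $\gamma>1$ then
$\Delta q\in\smoo^{\gamma-1}$. In both cases $q\in\smoo^{\gamma+\gamma'}$. Also $|\nabla^mq|\lesssim y^{-m}$ for
all $m$. Apply Result~\ref{R:std}$(b)$, on discs of radius $y/2$, to $q$ minus its Taylor polynomial at the
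nearest boundary point. This gives $q\in\Lambda(\gamma+\gamma')$. Then $\wt b\in\Lambda(\gamma+\gamma')$ by
\eqref{E:factor}.

Finally, write $F_w=(\bdy\sigma(F_w)/\sigma_W)\nu+u$, where $u\in\ker\bdy\sigma$ and
$|u|\lesssim\delta^{\gamma'-1}$. Lemma~\ref{L:image} for $G$ gives $\bdy r(Pu)\lap\delta^{\gamma'-1/2}$. Hence
\[
 r_w=\bdy r(PF_w)=b\,\bdy\sigma(F_w)/\sigma_W+o(1).
\]
Since $\bdy\sigma(F_w)$ is bounded and $|r_w|\geq1/2$, $|b|$ is bounded away from $0$.
\end{proof}

\section{An inequality at points where the Levi form is not too small}\label{S:ineq}

\begin{proposition}\label{P:key}
Suppose $F,G\in\smoo^\gamma$ near $x$ and $F(x)$, and that one of the following holds.
\begin{itemize}
 \item[$(a)$] We are in case {\rm(P)} and $0\leq\gamma\leq1/2$. Put $k=1$ and $c=1/10$.
 \item[$(b)$] $\gamma>1/2$ is not an integer. Fix an integer $k>\gamma+2$ and put $c=(\gamma'-1/2)/2$.
\end{itemize}
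Then there is a neighbourhood of $x$ with this property. For every $\eta>0$ there are $t,\delta_0,C>0$
such that
\begin{equation}\label{E:key}
 \delta\,|\bdy_w^kV|\leq\eta\,|\bdy_w^{k-1}V|+C\delta^{\gamma+c-k}
\end{equation}
at each point $p$ of the neighbourhood where $\delta<\delta_0$ and
\begin{equation}\label{E:levi}
 \Lev(v)\geq t\delta|v|^2\quad\text{for all } v\in\ker\bdy r(p).
\end{equation}
\end{proposition}

\begin{proof}
We first derive an inequality that does not use \eqref{E:levi}. Put
\[
 U=\bdy_w^k\wt V,\qquad K=\bdy_w^k\wt b,\qquad E=\delta|U|+\sum\nolimits_{j<k}|\bdy_w^j\wt V| .
\]
Let $v=U^T(p)$, regarded as a constant vector, and let $\bdy_{\bar v}$ be the antiholomorphic derivative
along $v$. Since $\vartheta=\bdy r+O(r)$, Leibniz's rule applied to $\wt b=\vartheta\cdot\wt V$ gives
\begin{equation}\label{E:Uv}
 |U-v|\lesssim|K|+E .
\end{equation}
Since $V$ is holomorphic,
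\[
 \bdy_{\bar v}\wt b=(\bdy_{\bar v}\vartheta)\cdot\wt V-2i\,\wt b\sum\nolimits_j(\theta_{\bar j}\circ F)\,\overline{(F'v)_j}.
\]
Apply $\bdy_w^k$, noting that it does not act on $\overline{F'v}$. At $p$ we have $\bdy r(v)=0$, and so
$(\bdy_{\bar v}\vartheta)\cdot v=-\Lev(v)+O(\delta|v|^2)$. With \eqref{E:Uv}, we obtain
\begin{equation}\label{E:basic}
 |\Lev(v)|\lesssim|\bdy_{\bar v}K|+(|K|+E)|v|+|Q|,
\end{equation}
where $Q:=\sum_j\bdy_w^k\big(\wt b\cdot\theta_{\bar j}\circ F\big)\,\overline{(F'v)_j}$.

The function $K$ is a polynomial in holomorphic functions of polynomial growth, with coefficients that are
smooth functions of $(p,F(p))$. So, for a level disc $g$, Cauchy's estimates bound all derivatives of $K\circ g$
on $\frac12\overline\D$ by constant multiples of one fixed power of $1/\delta$. By Result~\ref{R:std}$(b)$, a
bound for $K$ on $g$ is then also a bound for the derivative of $K\circ g$ at $0$.

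\smallskip
\emph{Case $(a)$.} By Proposition~\ref{P:normal}$(a)$ and Lemma~\ref{L:quartic},
\[
 K\lap\delta^{\gamma-1/2},\qquad \bdy_{\bar v}K\lap\delta^{\gamma-1/2}\|v\| .
\]
If $\gamma>0$ this holds at all points near $x$. If $\gamma=0$ it holds at points satisfying \eqref{E:levi} with
$t\geq1$. By Lemmas~\ref{L:quartic} and~\ref{L:image},
\[
 |F'v|\lesssim\|v\|,\qquad \ell_2(F'v)+|\bdy\sigma(F'v)|\lap\delta^{1/2}\|v\| .
\]
Suppose that $\ell_2(F_w)\lap\delta^{\beta-1/2}$ for some $\beta\in[0,\gamma]$. By \eqref{E:apriori}, this is
true for $\beta=0$. We have $Q=\wt b\,\bdy\dbar\theta(F_w,\overline{F'v})+O(|K||F'v|)$ and
$F_w\lap\delta^{\gamma-1}$. So Lemma~\ref{L:theta} gives $Q\lap\delta^{\beta-1/2}\|v\|$. Thus \eqref{E:basic}
becomes
\begin{equation}\label{E:low}
 \ell_1(v)^2\leq CE|v|+C_\eps\delta^{\beta-1/2-\eps}\|v\| .
\end{equation}

\noindent\textbf{Claim.} \emph{We may take $\beta=\max(0,\gamma-1/8)$.}

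\smallskip
We may assume $\gamma>1/8$, so that \eqref{E:low} holds with $\beta=0$ at all points near $x$. We have
$E\lap\delta^{\gamma-1}$ and $U\lap\delta^{\gamma-2}$. Hence
\[
 \ell_1(U)^2\lap\delta^{2\gamma-3}+\delta^{\gamma-11/4}+\delta^{-1}\ell_1(U).
\]
As $\gamma\leq1/2$, this gives $\ell_1(U)\lap\delta^{\gamma-13/8}$. By \eqref{E:apriori},
\[
 \ell_1(\bdy_wV)\leq\ell_1(U)+C|F_w|\,\ell_1(V)\lap\delta^{\gamma-13/8}.
\]
The seminorm $\ell_1$ does not depend on $\im w$. Integrating in $\im w$, we get
$\ell_1(V)\lap\delta^{\gamma-5/8}$. Interchanging $F$ and $G$ gives $\ell_2(F_w)\lap\delta^{\gamma-5/8}$.
\hfill$\blacktriangleleft$

\smallskip
Now assume \eqref{E:levi} with $t\geq1$. Then $|v|\leq(t\delta)^{-1/2}\ell_1(v)$ and
$\|v\|\lesssim\delta^{-3/4}\ell_1(v)$. So \eqref{E:low} and the claim give
\[
 \delta|v|\leq(\delta/t)^{1/2}\ell_1(v)\leq CE/t+C_\eps\delta^{\gamma-7/8-\eps}.
\]
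Here $E=\delta|U|+|V|$, and $C$ does not depend on $t$. Moreover,
$\delta|\bdy_wV|\leq\delta|U|+C\delta|F_w||V|$, and $\delta|F_w|\to0$ as $\delta\to0$. Together with
\eqref{E:Uv}, this gives \eqref{E:key} for large $t$ and small $\delta$.

\smallskip
\emph{Case $(b)$.} We use two consequences of the product and chain rules. If $u_1\in\Lambda(a_1)$ and
$u_2\in\Lambda(a_2)$ with $a_1>0$, put $a=\min(a_1+a_2,\,a_2+1,\,a_1)$. Then, for $j\geq a$,
\begin{equation}\label{E:leib}
 \bdy_w^j(u_1u_2)-u_1\bdy_w^ju_2\lap\delta^{a-j}.
\end{equation}
If $\chi$ is smooth, then $\chi\circ F\in\Lambda(\gamma)$ and
\begin{equation}\label{E:chain}
 \bdy_w^k(\chi\circ F)-\bdy\chi(\bdy_w^kF)\lap\delta^{\gamma+\gamma'-k}.
\end{equation}
By \eqref{E:P}, $V\in\Lambda(\gamma-1)$. So \eqref{E:leib} gives
\begin{equation}\label{E:UV}
 U-\exp(-2i\,\theta\circ F)\,\bdy_w^kV\lap\delta^{\gamma+\gamma'-1-k},\qquad
 E\leq\delta|U|+|\bdy_w^{k-1}V|+C_\eps\delta^{\gamma+\gamma'-k-\eps}.
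\end{equation}

Let $L_1,\dots,L_{n-1}$ be the frame $L_j=\bdy/\bdy z_j-(\vartheta_j/\vartheta_n)e$ of $\ker\vartheta$. Then
\begin{equation}\label{E:tang}
 L_jF\in\Lambda(\gamma-1/2),\quad\text{and $L_jF$ is bounded.}
\end{equation}
To see this, let $m>\gamma$. Cauchy's estimate for $\bdy_w^mF$ on tangential discs of radius comparable to
$\delta^{1/2}$ gives $|\bdy_w^mL_jF|\lesssim\delta^{\gamma-1/2-m}$. Since $\bdy_{\bar w}L_jF$ is flat on the
boundary, integration in $\im w$ gives the bounds of lower order.

It follows from \eqref{E:tang} that $|F'v|\lesssim|v|$. By Proposition~\ref{P:normal}$(b)$, \eqref{E:leib}
and \eqref{E:chain},
\[
 |Q|\leq\big(C|\bdy_w^kF|+C_\eps\delta^{\gamma+\gamma'-k-\eps}\big)|v| .
\]
To estimate $\bdy_w^kF$, write the identity $F'V=\nu$ in the form
\[
 (b/\vartheta_n)F_w+\sum\nolimits_{j<n}V_j\,L_jF=\nu
\]
and apply $\bdy_w^{k-1}$. Recall that $b\in\Lambda(\gamma)$ is bounded away from $0$. By \eqref{E:leib} and
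\eqref{E:tang},
\[
 |\bdy_w^kF|\leq C|\bdy_w^{k-1}V|+C_\eps\delta^{\gamma+\gamma'-1/2-k-\eps}.
\]
Next, Proposition~\ref{P:normal}$(b)$ gives $K\lap\delta^{\gamma+\gamma'-k}$. Tangential discs of radius
comparable to $\delta^{1/2}$ then give $\bdy_{\bar v}K\lap\delta^{\gamma+\gamma'-1/2-k}|v|$. Insert these
bounds and \eqref{E:levi} into \eqref{E:basic}. We get
\[
 t\delta|v|\leq C\big(\delta|U|+|\bdy_w^{k-1}V|\big)+C_\eps\delta^{\gamma+\gamma'-1/2-k-\eps},
\]
with $C$ independent of $t$. Together with \eqref{E:Uv} and \eqref{E:UV}, this gives \eqref{E:key} for
large $t$ and small $\delta$.
\end{proof}

\section{The proofs of Theorems~\ref{T:min} and~\ref{T:sing}, and their consequences}\label{S:proofs}

It remains to find points at which \eqref{E:levi} holds. We do this with a weight whose exponent varies
from point to point.

\begin{proposition}\label{P:gain}
Let $x$ be a tame point with $\gamma_*:=\gamma_F(x)<\infty$. There is $\eta_0>0$ such that the following
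holds for every sufficiently small ball $B$ centred at $x$. Let $\psi$ be H\"older continuous on
$\overline B\cap\overline\OM_1$ and smooth on $B\cap\OM_1$, with Levi form bounded below by a positive
multiple of the Euclidean metric. Suppose that
\[
 \psi(x)=\gamma_*,\qquad|\psi-\gamma_*|<\eta_0,\qquad\gamma_F>\psi\ \text{ on }\bdy B\cap\bdy\OM_1 .
\]
Then $G\in\smoo^{\gamma_1}$ near $F(x)$ for some $\gamma_1>\gamma_*$.
\end{proposition}

\begin{proof}
Choose $\gamma,k,c$ as in Proposition~\ref{P:key}, with $\gamma\leq\gamma_*<\gamma+c$. We use case $(a)$ if
$\gamma_*\leq1/2$ and case $(b)$ otherwise, and we take $\gamma<\gamma_*$ unless $\gamma_*=0$. Fix finitely
many pairs $(e,\nu)$ as in Section~\ref{S:prelim} such that the vectors $\bdy_w^kV$ linearly determine
$\nabla^kP$. This is possible because $e$ and $\nu$ range over open sets of directions. Let $B$ be so small
that all our estimates hold near $\overline B$ for each pair.

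If $\eta_0$ is small, we can add a small positive constant to $\psi$ and obtain a function $s$ with
\[
 s(x)>\gamma_*,\qquad\gamma-1<s<\gamma+c,\qquad\gamma_F>s\ \text{ on }\bdy B\cap\bdy\OM_1 .
\]
Fix one of the pairs. For $a>0$, consider on $B\cap\OM_1$ the function
\[
 \Phi_a:=|\bdy_w^kV|\;r^{k+2-\gamma}\,(r+a)^{\gamma-1-s}\leq|\bdy_w^kV|\,r^{k+1-s}.
\]

\noindent\textbf{Claim.} \emph{The functions $\Phi_a$ are bounded uniformly in $a$.}

\smallskip
By \eqref{E:P}, each $\Phi_a$ tends to $0$ at $\bdy\OM_1$. By \eqref{E:P} and the inequality $\gamma_F>s$,
the $\Phi_a$ are uniformly bounded near $\bdy B$. They are also uniformly bounded on $\{r\geq\delta_1\}$ for each
$\delta_1>0$. Suppose the claim is false. Then, for small $a$, the function $\Phi_a$ attains its maximum at a
point $p=p_a$. These points stay away from $\bdy B$, and $\Phi_a(p)\to\infty$ and $\delta=r(p)\to0$ as $a\to0$.

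The complex Hessian of $\log\Phi_a$ at $p$ is non-positive, while $\log|\bdy_w^kV|$ is plurisubharmonic.
Evaluate on $v\in\ker\bdy r(p)$, where all terms containing $\bdy r(v)$ drop out. We find
\[
 \Big(\frac{k+2-\gamma}{\delta}-\frac{s-\gamma+1}{\delta+a}\Big)\Lev(v)\geq
 \log\frac1{\delta+a}\;\bdy\dbar s(v,\bar v).
\]
The factor in parentheses is positive and is $O(1/\delta)$. So, given any $t$, \eqref{E:levi} holds at $p$
once $a$ is small.

Let $p_y=p+i(y-\delta)e$, so that $r(p_y)=y$. For some fixed $y_0>0$, these points lie in $B$ for
$\delta\leq y\leq y_0$. As $s$ is H\"older continuous, $|s(p_y)-s(p)|\log(1/y)$ is bounded. Also
$(y+a)/(\delta+a)\leq y/\delta$. Hence the inequality $\Phi_a(p_y)\leq\Phi_a(p)$ gives
\[
 |\bdy_w^kV(p_y)|\lesssim(y/\delta)^{s(p)-k-1}\,|\bdy_w^kV(p)| .
\]
Since $s<\gamma+c<k$, integration in $y$ yields
\[
 |\bdy_w^{k-1}V(p)|\leq C_0+C_0\,\delta\,|\bdy_w^kV(p)|,
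\]
with $C_0$ independent of $a$. Now apply Proposition~\ref{P:key} with $\eta=1/(2C_0)$. We get
$\delta|\bdy_w^kV(p)|\lesssim\delta^{\gamma+c-k}$. So $\Phi_a(p)\lesssim\delta^{\gamma+c-s(p)}\leq1$, a
contradiction. \hfill$\blacktriangleleft$

\smallskip
Let $a\to0$. We obtain $|\nabla^kP|\lesssim\delta^{s_1-1-k}$ near $x$, for any $s_1\in(\gamma_*,s(x))$. Take
$s_1$ to be a non-integer, with $s_1<1$ if $\gamma_*<1$.

If $s_1<1$, integration gives $|P|\lesssim\delta^{s_1-1}$. By Lemma~\ref{L:hopf} and
Result~\ref{R:std}$(a)$, $G\in\smoo^{\gamma_1}$ for every $\gamma_1<s_1$. If $s_1>1$, then
$P\in\smoo^{s_1-1}$. So $G$ is Lipschitz. Since also $G\in\smoo^\gamma$ and $\gamma>s_1-1$, we get
$G'=P\circ G\in\smoo^{s_1-1}$, that is, $G\in\smoo^{s_1}$.
\end{proof}

\begin{proof}[The proof of Theorem~\ref{T:min}]
Suppose $\gamma_F-\psi$ has a local minimum at $x$. Subtract from $\psi$ a small multiple of the squared
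distance to $x$, and add a constant. We may then assume that $\psi(x)=\gamma_F(x)$ and that $\gamma_F>\psi$ on a
punctured neighbourhood of $x$ in $\bdy\OM_1$. By Proposition~\ref{P:gain}, $G\in\smoo^{\gamma_1}$ near $F(x)$
for some $\gamma_1>\gamma_F(x)$.

In particular, $\psi\circ G$ is H\"older continuous near $F(x)$. It is smooth and plurisubharmonic in $\OM_2$.
Also $\gamma_G=\gamma_F\circ G$. Take a small ball $B$ centred at $F(x)$. The lower semicontinuous function
$\gamma_G-\psi\circ G$ has a positive lower bound on $\bdy B\cap\bdy\OM_2$. So, for small $\eps>0$, the function
$\psi\circ G+\eps|\cdot-F(x)|^2$ satisfies the hypotheses of Proposition~\ref{P:gain} with $G$ in place of
$F$. Hence $F\in\smoo^{\gamma_2}$ near $x$ for some $\gamma_2>\gamma_F(x)$. This contradicts the definition of
$\gamma_F(x)$.
\end{proof}

\begin{proof}[The proof of Theorem~\ref{T:sing}]
Suppose a smooth strictly plurisubharmonic function $\psi$ has a local maximum on $\Sigma_F$ at $x_0$. As above,
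we may assume that the maximum is strict. After adding a constant, we have $\psi(x_0)>0$ and $\psi<0$ on
$\Sigma_F\cap\bdy B$, for a small ball $B$ around $x_0$. By the definition of $\Sigma_F$, there is $x_1\in B$ with
$\gamma_F(x_1)<\infty$ and $\psi(x_1)>0$.

Choose $m>0$ with $\gamma_F(x_1)-m\psi(x_1)<0$. The function $\gamma_F-m\psi$ is lower semicontinuous on
$\overline B\cap\bdy\OM_1$. It is positive on $\bdy B$, since $\gamma_F=\infty$ off $\Sigma_F$. So it attains a
negative minimum at a point of $B$, where $\gamma_F$ is finite. This contradicts Theorem~\ref{T:min}.
\end{proof}

\begin{proof}[The proof of Theorem~\ref{T:global}]
Every boundary point is tame, and $\Sigma_F$ is compact. If $\Sigma_F$ were non-empty, the given strictly
plurisubharmonic function would attain a maximum on it. This contradicts Theorem~\ref{T:sing}.
\end{proof}

\begin{proof}[The proof of Corollary~\ref{C:removable}]
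Suppose $x\in\Sigma_F$, and work in a chart around $x$. If $\Sigma_F$ is totally disconnected, it has a compact,
relatively open subset that contains $x$ and lies in the chart. The function $|\cdot|^2$ attains a maximum on
this subset, contrary to Theorem~\ref{T:sing}.

If $\Sigma_F$ has zero $2$-dimensional measure, then $\Sigma_F\cap\bdy B$ has zero length for almost every small
ball $B$ centred at $x$. Compact sets of zero length are polynomially convex \cite[Section~1.6]{St}. So there
is a polynomial $h$ with $|h|<|h(x)|$ on $\Sigma_F\cap\bdy B$. For small $\eps>0$, the function
$|h|^2+\eps|\cdot|^2$ attains its maximum over $\Sigma_F\cap\overline B$ inside $B$. This again contradicts
Theorem~\ref{T:sing}.
\end{proof}

The last corollary needs the following theorem.

\begin{result}[Bharali--Zimmer \cite{BZ1}]\label{R:BZ}
Let $D\subset\C^n$ be a bounded pseudoconvex domain with $\smoo^2$-smooth boundary. Let $\OM\subset\C^n$ be a
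Goldilocks domain that satisfies an interior-cone condition. Then every proper holomorphic map
$D\to\OM$ extends continuously to $\overline D$.
\end{result}

\begin{proof}[The proof of Corollary~\ref{C:gold}]
By Result~\ref{R:BZ}, the map and its inverse extend continuously to the closures. The extensions are
inverse to each other, so Theorem~\ref{T:global}$(a)$ applies.
\end{proof}

\end{document}
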